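\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\ba}{\mathbf{a}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\AS}{AS}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}

\title{Near-Optimal Bounds on the Average Sensitivity\\ of Sparse Threshold Circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to logarithmic factors, the largest average sensitivity of a threshold circuit with depth $d\ge2$, $W$ wires and arbitrary real weights. It is $W^{1-1/\nu_d}$, where $\nu_2,\nu_3,\ldots=3,7,17,41,\ldots$ grows like $(1+\sqrt2)^d$. As a consequence, $\widetilde\Theta(n^{1+1/(\nu_d-1)})$ wires are necessary and sufficient to approximate the parity of $n$ bits at every fixed depth. Matching bounds were previously known only at depth two. We also show that pseudorandom functions, if constant-depth threshold circuits of polynomial size can compute them at all, have wire complexity $n^{1+\Theta((1+\sqrt2)^{-d})}$ at depth $d$. This improves both the upper and the lower bound of Fan, Li and Yang. The proof treats the bottom gates on a random subcube as dithered one-bit measurements, and moves in the kernel of the few measurements whose dither is small. Each variable is then charged to the first scale at which it enters this kernel. The exponent is unchanged for polynomial threshold gates of any fixed degree.
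\end{abstract}

\section{Introduction}\label{sec:intro}
A threshold circuit is a directed acyclic graph whose nodes are variables $x_1,\ldots,x_n\in\{-1,1\}$ and gates, one of which is the output. A gate that receives the values $u_1,\ldots,u_r$ returns
\begin{align*}
\sign(a_1u_1+\cdots+a_ru_r+b),
\end{align*}
where the weights and the bias are arbitrary real numbers and $\sign(0)=1$. The edges are called wires, and they may skip layers. The depth is the largest number of gates on a directed path. We write $\calT(d,W)$ for the Boolean functions computed in depth at most $d$ with at most $W$ wires.

The average sensitivity of $f:\{-1,1\}^n\to\{-1,1\}$ is
\begin{align*}
\AS(f):=\sum_{j=1}^n\PP\big(f(\bx)\ne f(\bx^{\oplus j})\big),
\end{align*}
where $\bx$ is uniform and $\bx^{\oplus j}$ is $\bx$ with its $j$th coordinate negated. Bounds on this quantity give average-case lower bounds, learning algorithms and attacks on pseudorandom functions \cite{LMN,OD}. Its extremal order is known for bounded-depth AND/OR circuits, by the work of Linial, Mansour and Nisan \cite{LMN} and of Boppana \cite{Bop}. A single threshold gate on $n$ variables satisfies
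\begin{align}\label{single}
\AS(f)\le\sqrt n,
\end{align}
see \cite{GL,OD}, and the same order holds for polynomial threshold functions of fixed degree \cite{Kane,OAI}. This paper treats the class $\calT(d,W)$.

The question is closely tied to the parity function $\chi_n(\bx)=x_1\cdots x_n$, whose average sensitivity is $n$. Parity can be computed in depth $d$ with $n^{1+O(\phi^{-d})}$ wires, where $\phi=(1+\sqrt5)/2$ \cite{PS}; see also \cite{BBL}. Impagliazzo, Paturi and Saks \cite{IPS} proved that computing it on \emph{all} inputs at a fixed depth $d$ takes $\Omega(n^{1+1/(\nu_d-1)})$ wires, where
\begin{align}\label{nu}
\nu_0=\nu_1=1,\qquad \nu_{d}=2\nu_{d-1}+\nu_{d-2},\qquad\text{that is,}\qquad \nu_d=\frac{(1+\sqrt2)^d+(1-\sqrt2)^d}{2}.
\end{align}
Zhou and Li \cite{ZL} recently lowered the base $1+\sqrt2$ to $2$. Both proofs fix variables in a way that depends on the circuit, so they do not apply to circuits that are correct only on \emph{most} inputs.

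For such circuits, Kane and Williams \cite[Theorem 1.4]{KW} showed that $\Theta(n^{3/2})$ wires are necessary and sufficient at depth two. Chen, Santhanam and Srinivasan \cite{CSS} proved correlation bounds against $n^{1+c^{-d}}$ wires at every depth, for a large constant $c$. Their random restrictions were developed further in \cite{KKL,Tell,CT,HHTT}, and they yield sublinear sensitivity bounds in a similar range. To our knowledge, neither the extremal average sensitivity nor the number of wires needed to approximate parity was known for any $d\ge3$. Even the base of the exponential dependence on $d$ was open.

The same gap appears in cryptography. Fan, Li and Yang \cite{FLY} showed that, if constant-depth threshold circuits of polynomial size compute pseudorandom functions, then $n^{1+O(\phi^{-d})}$ wires suffice at depth $d$. They also showed that $n^{1+\Omega(c^{-d})}$ wires are necessary for a larger constant $c$. The correct base marks the point beyond which black-box natural proofs of lower bounds cannot go.

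This paper closes both gaps. We show that
\begin{align}\label{headline}
\max_{f\in\calT(d,W)}\AS(f)=\widetilde\Theta\big(W^{1-1/\nu_d}\big)
\end{align}
for every fixed $d\ge2$, and that the base is $1+\sqrt2$ both for approximating parity and for pseudorandom functions. Here and below a tilde hides polylogarithmic factors, $A\lesssim B$ means $A\le CB$ for a universal constant $C$, and $\log$ is the natural logarithm.

Our argument resembles the construction lemma of Chen, Mazumdar and Yuan \cite[Lemma 1]{CMY} for one-bit compressed sensing. They find a direction that dithered measurements $\sign(\ba_i^\top\bx+\tau_i)$ cannot detect. A small-ball bound shows that few dithers $\tau_i$ are small, the direction is taken in the kernel of the corresponding rows, and a sub-Gaussian bound handles all other rows. The bottom gates of a circuit become measurements of this form once most variables are fixed at random, with the fixed variables supplying the dither. On the cube, the kernel step amounts to setting aside the variables read by certain gates, an operation that also underlies \cite{IPS,CSS}.

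Three further ingredients lead to the exact exponent. We bound the number of variables outside the kernel sharply at every scale. We charge each variable to the first scale at which it enters the kernel, so that no failure probability is lost to Markov's inequality. Finally, we build circuits that attain the resulting recursion.

Section \ref{sec:main} states the results and Section \ref{sec:proof} proves them. Section \ref{sec:ext} covers polynomial threshold gates, growing depth and learning. Section \ref{sec:conclusion} lists what remains open.

\section{Main Results}\label{sec:main}
\subsection{Average Sensitivity}
The first theorem is the upper bound in (\ref{headline}). Its constant depends on neither the depth, the weights nor the number of variables.

\begin{theorem}[Sensitivity bound]\label{thm:upper}
Let $d\ge2$ and $W\ge2$. Every $f\in\calT(d,W)$ satisfies
\begin{align*}
\AS(f)\lesssim W^{1-1/\nu_d}\log W.
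\end{align*}
\end{theorem}

The bound is attained by circuits that approximate parity.

\begin{theorem}[Circuits that approximate parity]\label{thm:circuit}
Let $d\ge2$, $n\ge2$ and $0<\varepsilon<1/2$. There is a threshold circuit of depth at most $d$, with weights $\pm1$ and at most
\begin{align*}
8d\,n^{1+1/(\nu_d-1)}\log(2n/\varepsilon)
\end{align*}
wires, that agrees with $\chi_n$ on at least a $1-\varepsilon$ fraction of the inputs.
\end{theorem}

\begin{corollary}\label{cor:as}
For all $d\ge2$ and $W\ge2$,
\begin{align*}
\frac{W^{1-1/\nu_d}}{d\log W}\lesssim\max_{f\in\calT(d,W)}\AS(f)\lesssim W^{1-1/\nu_d}\log W.
\end{align*}
\end{corollary}

\begin{corollary}\label{cor:parity}
Let $d\ge2$, $n\ge2$ and $\gamma>0$. If $f\in\calT(d,W)$ agrees with $\chi_n$ on at least a $\frac12+\gamma$ fraction of the inputs, then
\begin{align*}
W\gtrsim\Big(\frac{\gamma^2n}{\log n}\Big)^{1+1/(\nu_d-1)}.
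\end{align*}
\end{corollary}

\begin{rem}
For fixed $d$ and fixed $\gamma<1/2$, Theorem \ref{thm:circuit} and Corollary \ref{cor:parity} match up to logarithmic factors. At depths $2,3,4,5$ the extremal average sensitivity is therefore about $W^{2/3}$, $W^{6/7}$, $W^{16/17}$, $W^{40/41}$. Approximating parity takes about $n^{3/2}$, $n^{7/6}$, $n^{17/16}$, $n^{41/40}$ wires. The first of these four values is due to \cite{KW}.
\end{rem}

\begin{rem}\label{rem:random}
Let $\br$ be uniform on $\{-1,1\}^n$, and let $\odot$ denote the coordinatewise product. If $f$ is the function from Theorem \ref{thm:circuit}, then $f(\bx\odot\br)\chi_n(\br)=\chi_n(\bx)$ with probability at least $1-\varepsilon$ for every fixed $\bx$. Conversely, a bounded-error randomized circuit yields an approximating circuit by averaging. So the exponent of \cite{IPS} is the exact one for randomized circuits, although it is not exact for deterministic ones. At depth three, for instance, randomized circuits use $\widetilde O(n^{7/6})$ wires, whereas deterministic circuits need $\widetilde\Omega(n^{61/48})$ \cite{ZL}.
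\end{rem}

\subsection{Pseudorandom Functions}
A keyed family $F_\kappa:\{-1,1\}^n\to\{-1,1\}$ is \emph{pseudorandom} if no polynomial-time oracle algorithm distinguishes $F_\kappa$, for a random key $\kappa$, from a uniformly random function with non-negligible advantage. We say that the family lies in $\calT(d,W)$ if $F_\kappa\in\calT(d,W)$ for every key.

\begin{theorem}[Wire complexity of pseudorandom functions]\label{thm:prf}
Fix $d\ge2$.
\begin{enumerate}
\item[(i)] Every pseudorandom family in $\calT(d,W)$ has $W\gtrsim(n/\log n)^{1+1/(\nu_d-1)}$ for all large $n$.
\item[(ii)] Suppose that some pseudorandom family lies in $\calT(d_0,n^c)$, for constants $d_0$ and $c\ge1$. If $d\ge d_0+2$ and $\nu_{d-d_0}\ge c+1$, then some pseudorandom family lies in $\calT(d,W)$ with
\begin{align*}
W=\widetilde O\big(n^{1+2/(\nu_{d-d_0}-1)}\big).
\end{align*}
\end{enumerate}
\end{theorem}

\begin{rem}
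The hypothesis of (ii) is necessary for the question to have content, and it follows from standard number-theoretic assumptions \cite{NR}. Under it, the optimal number of wires at large depth is $n^{1+\Theta((1+\sqrt2)^{-d})}$, with implied constants depending on $d_0$. In particular, at large depth pseudorandom functions need polynomially fewer wires than the exact computation of parity, by \cite{ZL}.
\end{rem}

\section{Proofs}\label{sec:proof}
An \emph{input wire} is a wire that leaves a variable. For $V\le W$, let $\calT(d,W,V)$ consist of the functions computed in depth at most $d$ with at most $W$ wires, of which at most $V$ are input wires. We assume that every gate has a path to the output. A \emph{bottom gate} is a gate, other than the output, that receives only input wires.

A \emph{$p$-random restriction} is a pair $(S,\bx_{S^c})$. The set $S\subset[n]$ contains each index independently with probability $p$, and $\bx$ is uniform and independent of $S$. Under such a restriction, the gate $\sign(\ba^\top\bx+b)$ becomes
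\begin{align*}
\sign(\ba_S^\top\bx_S+\tau),\qquad\text{with dither}\quad\tau=b+\ba_{S^c}^\top\bx_{S^c}.
\end{align*}
We call the gate \emph{$\Lambda$-critical} if $\ba_S\ne\mathbf 0$ and $|\tau|\le\Lambda\|\ba_S\|_2$. The dither obeys the following small-ball bound, whatever the weights.

\begin{lem}[Small-ball lemma]\label{lem:smallball}
Let $\Lambda\ge1$, and let $1/p$ be a positive integer. Under a $p$-random restriction, any gate is $\Lambda$-critical with probability at most $43\Lambda\sqrt p$.
\end{lem}

Estimates of this kind appear in \cite{CSS,KKL,Tell,HHTT}. Appendix \ref{app} gives a short proof by the block argument of Peres \cite{Peres}.

The next lemma parallels the argument of \cite[Lemma 1]{CMY} on the cube, in three steps:
\begin{enumerate}
\item By the small-ball lemma, few variables are read by critical gates that have two or more free inputs.
\item Every other free coordinate lies in the kernel of those gates.
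\item By a sub-Gaussian bound, the gates that are not critical almost always return the sign of their dither.
\end{enumerate}
What remains of the bottom layer consists of gates with one free input, and these can be replaced by wires.

\begin{lem}[Construction lemma]\label{lem:construct}
Let $d\ge2$, $W\ge2$ and $f\in\calT(d,W,V)$. Put $\Lambda=\sqrt{8\log W}$ and $L=516\Lambda$, and let $p=2^{-t}$ for an integer $t\ge0$. A $p$-random restriction determines a set $B\subset S$, a number $V'\ge0$ and a function $g:\{-1,1\}^S\to\{-1,1\}$ with the following properties.
\begin{enumerate}
\item[(a)] $\EE|B|\le LVp^{3/2}$ and $\EE V'\le LW\sqrt p$.
\item[(b)] The function $g$ differs from the restriction of $f$ on at most a $2W^{-3}$ fraction of $\{-1,1\}^S$.
\item[(c)] Let $T\subset S\setminus B$, and fix the variables in $S\setminus T$ arbitrarily. The resulting restriction of $g$ has a circuit of depth at most $d-1$ with at most $W$ wires, of which at most $V'$ are input wires.
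\end{enumerate}
\end{lem}

\begin{proof}
Fix a circuit for $f$. Below, critical means $\Lambda$-critical. Call a bottom gate with weight vector $\ba$ \emph{crowded} if it is critical and $|S\cap\supp\ba|\ge2$. Let $B$ be the union of the sets $S\cap\supp\ba$ over the crowded gates. Let $V'$ be the number of wires that leave either a variable in $S$ or a critical bottom gate. Let $g$ be computed by the restricted circuit in which each non-critical bottom gate is replaced by the sign of its dither.

\emph{Proof of (a).} Lemma \ref{lem:smallball} gives $\EE V'\le pV+43\Lambda W\sqrt p\le LW\sqrt p$. If $p=1$, then $|B|\le V$ suffices for the other bound, so let $p\le1/2$.

Consider one bottom gate. For $j\in\supp\ba$, let $E_j$ be the event that the gate is $3\Lambda$-critical for the free set $S\setminus\{j\}$, with all other variables fixed according to $\bx$. This event is independent of $\{j\in S\}$. On $E_j\cap\{j\notin S\}$ the gate is $3\Lambda$-critical for $S$ itself. Lemma \ref{lem:smallball} thus gives $(1-p)\PP(E_j)\le129\Lambda\sqrt p$, and so
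\begin{align}\label{Ej}
\PP\big(E_j\cap\{j\in S\}\big)\le258\Lambda p^{3/2}.
\end{align}

Suppose the gate is crowded. Let $j^*$ maximize $|a_j|$ over $S$, and take any other $j\in S\cap\supp\ba$. The norm $\sigma=\|\ba_{S\setminus\{j\}}\|_2$ satisfies $\sigma\ge|a_{j^*}|\ge|a_j|>0$, so $\|\ba_S\|_2\le\sqrt2\sigma$. The dither for the free set $S\setminus\{j\}$ is $\tau+a_jx_j$, and
\begin{align*}
|\tau+a_jx_j|\le\sqrt2\Lambda\sigma+\sigma\le3\Lambda\sigma.
\end{align*}
Hence $E_j$ holds for all but at most one $j\in S\cap\supp\ba$, and so for at least half of them. By (\ref{Ej}), the gate contributes at most $516\Lambda p^{3/2}|\supp\ba|$ to $\EE|B|$. The supports of the bottom gates have total size at most $V$, which proves (a).

\emph{Proof of (b).} Condition on the restriction. A bottom gate with $\ba_S=\mathbf 0$ equals the sign of its dither. If $\ba_S\ne\mathbf 0$ and $|\tau|>\Lambda\|\ba_S\|_2$, then Hoeffding's inequality gives
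\begin{align*}
\PP\big(\sign(\ba_S^\top\bx_S+\tau)\ne\sign(\tau)\big)\le2e^{-\Lambda^2/2}=2W^{-4}.
\end{align*}
There are at most $W$ bottom gates, so a union bound proves (b).

\emph{Proof of (c).} Every crowded gate has $\ba_T=\mathbf 0$, so it is constant once $S\setminus T$ is fixed. Every other critical bottom gate is a constant or equals $\pm x_j$ for some $j\in T$. Absorb all constants into the biases. Redirect each wire that leaves a gate equal to $\pm x_j$ so that it leaves $x_j$, negating its weight if necessary. This removes every bottom gate, so the depth is now at most $d-1$. The number of wires has not grown, and every remaining input wire is counted in $V'$.
\end{proof}

\subsection{Technical Overview}
Lemma \ref{lem:construct} says nothing about the variables in $B$, and these may carry all of the sensitivity. We therefore halve $p$ repeatedly, and account for each variable at the first scale at which it leaves $B$. Ignoring logarithms, the contribution of scale $p$ to $\AS(f)$ obeys two bounds.
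\begin{enumerate}
\item (Counting.) The variables charged to scale $p$ belonged to $B$ at scale $2p$, so about $Vp^{3/2}$ of them are free. After division by the sampling rate $p$, they contribute at most $V\sqrt p$.
\item (Induction.) On these variables the circuit has depth $d-1$ and about $W\sqrt p$ input wires. They contribute at most $1/p$ times the sensitivity of such a circuit.
\end{enumerate}
The first bound improves as $p$ decreases, and the second deteriorates. At depth two, (\ref{single}) turns the second bound into $V^{1/2}p^{-1/4}$, and the two meet at the value $V^{2/3}$. At larger depth, balancing them produces the recurrence (\ref{nu}), provided that $V$ and $W$ are tracked separately.

\subsection{Proof of Theorem \ref{thm:upper}}
We first make the decomposition over scales precise.

\begin{lem}[Decomposition over scales]\label{lem:scales}
Let $f$, $d$, $W$, $V$ and $L$ be as in Lemma \ref{lem:construct}, and let $t_*=\lceil2\log_2W\rceil$. For $0\le t\le t_*$ there is a random function $g_t$ of $N_t\le V$ variables, computed in depth at most $d-1$ with at most $W$ wires and at most $V_t\le W$ input wires, such that
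\begin{align}\label{moments}
\EE N_t\le3LV2^{-3t/2},\qquad\EE V_t\le LW2^{-t/2},
\end{align}
and
\begin{align}\label{decomp}
\AS(f)\le17L+\sum_{t=0}^{t_*}2^t\,\EE\AS(g_t).
\end{align}
\end{lem}

\begin{proof}
Discard the variables that the circuit does not read, so that $n\le V$. Let $H_1,\ldots,H_n$ be independent of each other and of $\bx$, with $\PP(H_j\ge t)=2^{-t}$ for integers $t\ge0$. Put $S_t=\{j:H_j\ge t\}$. For any set $S$, write $B(S)$ for the set that the proof of Lemma \ref{lem:construct} assigns to the restriction $(S,\bx_{S^c})$. Let $B_t=B(S_t)$ and $B_{-1}=[n]$, and define
\begin{align*}
T_t=(S_t\cap B_{t-1})\setminus B_t,\qquad N_t=|T_t|.
\end{align*}
Since $N_t\le|B_{t-1}|$, Lemma \ref{lem:construct}(a) gives the first bound in (\ref{moments}).

Fix $j$, and let $P_j$ be the event $f(\bx)\ne f(\bx^{\oplus j})$. Let $t_j$ be the least $t\ge0$ such that $j\notin B(S_t\cup\{j\})$, with $t_j=\infty$ if there is none. Both $P_j$ and $t_j$ are determined by $\bx$ and the variables $H_{j'}$ with $j'\ne j$. If $H_j\ge t$, then $S_s\cup\{j\}=S_s$ for all $s\le t$. In that case $t_j=t$ implies $j\in T_t$, and $t_j>t$ implies $j\in B_t$. By independence,
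\begin{align*}
\PP(P_j,\ t_j=t)=2^t\,\PP(P_j,\ t_j=t,\ H_j\ge t)\le2^t\,\PP(P_j,\ j\in T_t),
\end{align*}
and likewise $\PP(t_j>t_*)\le2^{t_*}\PP(j\in B_{t_*})$. Summing over $j$ gives
\begin{align}\label{charge}
\AS(f)\le2^{t_*}\EE|B_{t_*}|+\sum_{t=0}^{t_*}2^t\,\EE\sum_{j\in T_t}\mathbf 1(P_j).
\end{align}
The first term is at most $LV2^{-t_*/2}\le L$.

Now fix $t$, and condition on $S_0,\ldots,S_t$ and $\bx_{S_t^c}$. This determines $B_t$. It also determines $B_{t-1}$, because $S_{t-1}^c\subset S_t^c$ for $t\ge1$. So $T_t$ is determined, while $\bx_{S_t}$ remains uniform.

Let $g$ and $V'$ be given by Lemma \ref{lem:construct} for $S_t$, and put $V_t=\min\{V',W\}$. Let $g_t$ be obtained from $g$ by fixing $S_t\setminus T_t$ according to $\bx$. Parts (a) and (c) of that lemma give the required circuit for $g_t$ and the second bound in (\ref{moments}). For each $j\in T_t$, the restrictions of $\bx$ and $\bx^{\oplus j}$ to $S_t$ are both uniform. Part (b) therefore yields
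\begin{align*}
\EE\sum_{j\in T_t}\mathbf 1(P_j)\le\EE\AS(g_t)+4nW^{-3}\le\EE\AS(g_t)+4W^{-2}.
\end{align*}
As $\sum_{t\le t_*}2^t\le4W^2$, the error terms add at most $16\le16L$ to (\ref{charge}). This proves (\ref{decomp}).
\end{proof}

We also need an elementary estimate. For $\alpha,\beta>0$ and $\eta\ge1/2$,
\begin{align}\label{geom}
\sum_{t\in\mathbb Z}\min\big\{\alpha2^{-t/2},\ \beta2^{\eta t/2}\big\}\le10\,\alpha^{\eta/(1+\eta)}\beta^{1/(1+\eta)}.
\end{align}
Indeed, the two expressions cross at the value $\alpha^{\eta/(1+\eta)}\beta^{1/(1+\eta)}$. The terms decay geometrically on both sides of the crossing, and $(1-2^{-1/2})^{-1}+(1-2^{-1/4})^{-1}<10$.

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Fix $W$, and set
\begin{align*}
K=(47L)^2,\qquad\theta_d=1-\frac{\nu_{d-1}}{\nu_d},\qquad\zeta_d=\frac{\nu_{d-1}-1}{\nu_d}.
\end{align*}
For $d\ge2$ we have $\frac12\le\theta_d\le1$, $\zeta_d\ge0$ and $\theta_d+\zeta_d=1-1/\nu_d$. We prove by induction on $d\ge2$ that, for all $V\le W$,
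\begin{align}\label{induct}
\AS(f)\le KV^{\theta_d}W^{\zeta_d}\qquad\text{for every }f\in\calT(d,W,V).
\end{align}
The theorem is the case $V=W$, since $K\lesssim\log W$. If $V<1$, then $f$ is constant, so assume $V\ge1$.

Apply Lemma \ref{lem:scales}. Since $\AS(g_t)\le N_t$, we have at every depth
\begin{align}\label{count}
2^t\,\EE\AS(g_t)\le3LV2^{-t/2}.
\end{align}

For $d=2$, each $g_t$ is a single gate. By (\ref{single}), (\ref{moments}) and Jensen's inequality, $2^t\,\EE\AS(g_t)\le\sqrt{3LV}\,2^{t/4}$. Combine this with (\ref{count}), and use (\ref{geom}) with $\eta=1/2$. We obtain
\begin{align*}
\AS(f)\le17L+10(3LV)^{2/3}\le KV^{2/3},
\end{align*}
which is (\ref{induct}) because $\theta_2=2/3$ and $\zeta_2=0$.

For $d\ge3$, the induction hypothesis, (\ref{moments}) and Jensen's inequality give
\begin{align*}
2^t\,\EE\AS(g_t)\le2^tK\big(LW2^{-t/2}\big)^{\theta_{d-1}}W^{\zeta_{d-1}}\le KLW^{1-1/\nu_{d-1}}\,2^{\eta t/2},\qquad\eta=2-\theta_{d-1}.
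\end{align*}
By the recurrence (\ref{nu}),
\begin{align*}
1+\eta=2+\frac{\nu_{d-2}}{\nu_{d-1}}=\frac{\nu_d}{\nu_{d-1}}.
\end{align*}
Hence $\eta/(1+\eta)=\theta_d$ and $(1-1/\nu_{d-1})/(1+\eta)=\zeta_d$. Using (\ref{count}) and (\ref{geom}) once more, we conclude that
\begin{align*}
\AS(f)&\le17L+10(3LV)^{\theta_d}(KL)^{1-\theta_d}W^{\zeta_d}\\
&\le\big(17L+30L\sqrt K\big)V^{\theta_d}W^{\zeta_d}\le KV^{\theta_d}W^{\zeta_d}.
\end{align*}
This completes the induction.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:circuit} and Corollaries \ref{cor:as}, \ref{cor:parity}}
As in Paturi and Saks \cite{PS}, each layer computes parities of blocks and passes them on as linear combinations of gates. As in the depth-two circuit of Kane and Williams \cite{KW}, we keep only the thresholds near the typical value of a block sum. This truncation saves wires twice, once when a block parity is computed and again when it is read. The block sizes below exploit both savings.

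\begin{proof}[Proof of Theorem \ref{thm:circuit}]
Let $s$ be the sum of $b$ signs. Their product is $\pi(s)=(-1)^{(b-s)/2}$. Given $h\ge1$, let $s_0<\cdots<s_m$ be the possible values of $s$ in $[-h,h]$. They are spaced two apart, so $m\le\min\{h,b\}$. Since $\pi(s_l)-\pi(s_{l-1})=2\pi(s_l)$, we have
\begin{align}\label{gadget}
\pi(s)=\pi(s_0)+\sum_{l=1}^m\pi(s_l)\big(1+\sign(s-s_l+1)\big)\qquad\text{whenever }|s|\le h.
\end{align}

Define the Pell numbers by $e_0=0$, $e_1=1$ and $e_t=2e_{t-1}+e_{t-2}$. Induction gives
\begin{align}\label{pell}
\nu_t=e_t+e_{t-1},\qquad\nu_t-1=2(e_1+\cdots+e_{t-1})\qquad(t\ge1).
\end{align}
Choose
\begin{align*}
k=\big\lceil n^{1/(\nu_d-1)}\big\rceil\ge2,\qquad\lambda=\sqrt{2\log(2n/\varepsilon)},\qquad b_t=k^{2e_t},\qquad h_t=\lambda k^{e_t}.
\end{align*}
The values of level $0$ are the $n_0=n$ inputs. If level $t-1$ has $n_{t-1}\ge2$ values, split them into $n_t=\lceil n_{t-1}/b_t\rceil$ blocks of size at most $b_t$. The values of level $t$ are the products over these blocks. By (\ref{pell}), $n_{t-1}=\lceil n/k^{\nu_t-1}\rceil$. The process therefore stops by level $d-1$, with the single value $\chi_n(\bx)$.

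The circuit has one layer for each level $t\ge1$. For each block, this layer contains the gates of (\ref{gadget}) with $h=h_t$. The right-hand side of (\ref{gadget}) is the \emph{representation} of the block's product, and an input represents itself. In place of $s$, the gates read the sum of the representations of the block's members. The output gate returns the sign of the last representation. The depth is at most $d$, and all weights are $\pm1$.

A representation at level $t-1$ involves at most $h_{t-1}$ nodes, and it is read by at most $h_t$ gates. Since $n_{t-1}\ge2$, we have $n_{t-1}\le2n/k^{\nu_t-1}$. By (\ref{pell}), the number of wires entering layer $t$ is at most
\begin{align*}
n_{t-1}h_{t-1}h_t\le\frac{2n}{k^{\nu_t-1}}\cdot\lambda^2k^{\nu_t}=2\lambda^2nk.
\end{align*}
The output gate has at most $n$ wires. As $k\le2n^{1/(\nu_d-1)}$, the total is at most $4d\lambda^2n^{1+1/(\nu_d-1)}$, which is the claimed bound.

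For uniform $\bx$, the true values at any one level are independent uniform signs. By Hoeffding's inequality, the true sum of a block used in layer $t$ exceeds $h_t=\lambda\sqrt{b_t}$ in absolute value with probability at most $2e^{-\lambda^2/2}=\varepsilon/n$. There are at most $n$ blocks in all, because $n_t\le n_{t-1}/2$. So with probability at least $1-\varepsilon$ every true sum lies in its window. On that event, (\ref{gadget}) and induction on $t$ show that every representation equals its true value.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:as}]
The upper bound is Theorem \ref{thm:upper}. For the lower bound, let $N=(W/(8d\log(8W)))^{1-1/\nu_d}$. It suffices to find $f\in\calT(d,W)$ with $\AS(f)\ge N/4$. If $N<2$, take $f=x_1$. Otherwise apply Theorem \ref{thm:circuit} with $n=\lfloor N\rfloor$ and $\varepsilon=1/4$. The circuit has at most $W$ wires. For each $j$, it agrees with parity at both $\bx$ and $\bx^{\oplus j}$ with probability at least $1/2$. Its average sensitivity is thus at least $n/2\ge N/4$.
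\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:parity}]
The Fourier formula $\AS(f)=\sum_{R\subset[n]}|R|\widehat f(R)^2$ \cite{OD} gives $\AS(f)\ge4\gamma^2n$. In particular $f$ depends on every variable, as $\widehat f([n])\ne0$, so $W\ge2$. The claim is immediate if $W>n^2$. Otherwise Theorem \ref{thm:upper} gives $\gamma^2n\lesssim W^{1-1/\nu_d}\log n$. Divide by $\log n$ and raise both sides to the power $\nu_d/(\nu_d-1)\le3/2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:prf}}
\begin{proof}[Proof of Theorem \ref{thm:prf}]
For (i), query the oracle at a uniform $\bx$ and at $\bx^{\oplus j}$ for a uniform $j$. A random function gives different answers with probability $1/2$, while $F_\kappa$ does so with probability $\AS(F_\kappa)/n$. For large $n$, some key must therefore satisfy $\AS(F_\kappa)\ge n/4$. The bound follows from Theorem \ref{thm:upper} as in the previous proof.

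For (ii), we hash the input before applying the given family $F$. This is Levin's trick, which is also used in \cite{FLY}. The saving comes from evaluating the hash only approximately.

Write $\nu=\nu_{d-d_0}$, $m=\lceil n^{1/(\nu-1)}\rceil$ and $\varepsilon=n^{-\log n}$. The new key has three independent parts: a key $\kappa$ for input length $m$, uniform subsets $R_1,\ldots,R_m\subset[n]$, and a uniform $\br\in\{-1,1\}^n$. Define
\begin{align*}
h_i(\bx)=\prod_{j\in R_i}x_j,\qquad\widetilde h_i(\bx)=C_i(\bx\odot\br)\,h_i(\br)\qquad(1\le i\le m).
\end{align*}
Here $C_i$ is the circuit of Theorem \ref{thm:circuit} for the parity of $R_i$, with depth at most $d-d_0$ and error $\varepsilon$; we take $C_i=h_i$ if $|R_i|\le1$. The new function is $F_\kappa\circ\widetilde h$. It has depth at most $d$. Since $c\le\nu-1$, its number of wires is at most
\begin{align*}
8dm\,n^{1+1/(\nu-1)}\log(2n/\varepsilon)+m^c=\widetilde O\big(n^{1+2/(\nu-1)}\big).
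\end{align*}

Consider a polynomial-time algorithm that makes at most $q$ queries. We change its oracle three times.

First, replace $F_\kappa\circ\widetilde h$ by $F_\kappa\circ h$. With the latter oracle, the queries are independent of $\br$. By Remark \ref{rem:random}, the probability that some query has $\widetilde h(\bx)\ne h(\bx)$ is at most $qm\varepsilon$. The two executions coincide outside this event.

Second, replace $F_\kappa$ by a uniformly random function of $m$ bits. This has a negligible effect, because $F$ is pseudorandom and $n$ is polynomial in $m$.

Third, pass to a uniformly random function of $n$ bits. The two executions can be coupled to coincide until two distinct queries collide under $h$. With the final oracle the queries are independent of $h$, so a collision has probability at most $q^22^{-m}$.

All three changes are negligible, so $F_\kappa\circ\widetilde h$ is pseudorandom.
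\end{proof}

\section{Extensions}\label{sec:ext}
\subsection{Polynomial Threshold Gates}
Suppose that each gate returns the sign of a polynomial of degree at most $\Delta$ in its inputs, where $\Delta$ is fixed. Kabanets, Kane and Lu \cite{KKL} proved superlinear wire bounds in this model. We use two published results, with a constant $C_\Delta$ depending only on $\Delta$.
\begin{itemize}
\item A gate of degree $\Delta$ on $u$ variables has average sensitivity at most $C_\Delta\sqrt u\,(\log2u)^{C_\Delta}$ \cite{Kane}.
\item Let $p,\delta\in(0,1/16]$. The probability that a $p$-random restriction of such a gate differs from each of the two constants on more than a $\delta$ fraction of its inputs is at most $C_\Delta(\sqrt p+\delta)(\log(1/p)\log(1/\delta))^{C_\Delta}$ \cite{KKL}.
\end{itemize}

The proof of Theorem \ref{thm:upper} uses Lemma \ref{lem:construct} only for $p\ge1/(2W^2)$. We verify that lemma in this range, with $L$ polylogarithmic in $W$. Now call a bottom gate critical if its restriction differs from each constant on more than a $W^{-4}$ fraction of its inputs. This has probability at most $L_0\sqrt p$, for a polylogarithmic $L_0$. Define $B$ and $V'$ as before, and obtain $g$ by replacing each non-critical bottom gate by the nearer constant. Parts (b) and (c) and the bound on $\EE V'$ follow as before, since substituting constants and literals does not raise degrees.

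It remains to bound $\EE|B|$. Consider a bottom gate that reads $r\ge2$ variables. Let $U$ be the number of them that are free, and let
\begin{align*}
Q(p)=\EE\big[U\,\mathbf 1(U\ge2\text{ and the gate is critical})\big].
\end{align*}
If $p\ge p_0:=1/(2r)$, then Chernoff's bound gives $\PP(U>20pr\log_2W)\le W^{-10}\le p^{3/2}$. Hence
\begin{align*}
Q(p)\le L_1rp^{3/2},\qquad L_1=20L_0\log_2W+1.
\end{align*}
If $p<p_0$, then any given set of at least two free inputs is at most $(p/p_0)^2(1-p_0)^{-r}\le2(p/p_0)^2$ times as likely at rate $p$ as at rate $p_0$. Hence $Q(p)\le2(p/p_0)^2Q(p_0)\le2L_1rp^{3/2}$. Summing over the bottom gates gives $\EE|B|\le2L_1Vp^{3/2}$.

Lemma \ref{lem:scales} and the induction step are unchanged. For the base case, enlarge $L$ so that a single gate on $u\le W$ variables has average sensitivity at most $L\sqrt u$. The bound for $d=2$ becomes $17L+10L^{2/3}(3LV)^{2/3}\le KV^{2/3}$, as required. Theorem \ref{thm:circuit} needs only gates of degree one.

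\medskip
\noindent\textbf{Takeaway.} {\it For fixed $d\ge2$ and $\Delta\ge1$, depth-$d$ circuits with $W$ wires and degree-$\Delta$ threshold gates have extremal average sensitivity $\widetilde\Theta(W^{1-1/\nu_d})$. Approximating parity in this model takes $\widetilde\Theta(n^{1+1/(\nu_d-1)})$ wires.}

\subsection{Growing Depth}
Since our constants do not depend on $d$, the results also locate the depth at which nearly linear size becomes sufficient. Fix $c>1$, and ask for a circuit with $n\log^cn$ wires that agrees with $\chi_n$ on two thirds of the inputs. Corollary \ref{cor:parity} forces
\begin{align*}
\Big(\frac{n}{36\log n}\Big)^{1/(\nu_d-1)}\lesssim\log^{c+1}n,
\end{align*}
so $\nu_d=\Omega_c(\log n/\log\log n)$. Conversely, let $d$ be the least depth with $n^{1/(\nu_d-1)}\le(\log n)^{(c-1)/2}$. Then $\nu_d=O_c(\log n/\log\log n)$, and Theorem \ref{thm:circuit} meets the wire budget for large $n$.

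\medskip
\noindent\textbf{Takeaway.} {\it For fixed $c>1$, the least depth at which $n\log^cn$ wires can approximate parity is}
\begin{align*}
\frac{\log\log n-\log\log\log n}{\log(1+\sqrt2)}+O_c(1).
\end{align*}

\subsection{Learning}
By Markov's inequality, the Fourier weight of $f$ above degree $k=2\AS(f)/\varepsilon$ is at most $\varepsilon/2$. The low-degree algorithm \cite{LMN,OD} then learns $f$ to error $\varepsilon$ from uniform examples in time ${\rm poly}(n^k,1/\varepsilon)$. By Theorem \ref{thm:upper}, $\AS(f)\le n^{1-\Omega(1)}$ when $W=n^{1+\gamma}$ and $\gamma<1/(\nu_d-1)$. For larger $\gamma$, Theorem \ref{thm:circuit} gives circuits with almost all of their Fourier weight at degree $n$.

\medskip
\noindent\textbf{Takeaway.} {\it For fixed $d\ge2$, $\varepsilon>0$ and $\gamma<1/(\nu_d-1)$, depth-$d$ threshold circuits with $n^{1+\gamma}$ wires can be learned to error $\varepsilon$ under the uniform distribution in time $2^{n^{1-\Omega(1)}}$. The low-degree algorithm cannot achieve this for any $\gamma>1/(\nu_d-1)$.}

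\section{Conclusion}\label{sec:conclusion}
We found the exponent of the extremal average sensitivity of threshold circuits at every depth. It gives the wire complexity of approximating parity and the base of the wire complexity of pseudorandom functions. The upper bound applies a kernel argument, similar to one used in one-bit compressed sensing, at all scales of a random restriction. The matching circuits use the same concentration of random sums to discard thresholds that are rarely needed.

Several questions remain. The two sides of Corollary \ref{cor:as} differ by a factor of order $d\log^2W$, and we do not know whether any logarithm is needed in Theorem \ref{thm:upper}. Theorem \ref{thm:prf} identifies the base for pseudorandom functions, but not their exponent at a given depth. Finally, we do not determine the cost of computing parity on \emph{every} input. Its base lies between the golden ratio \cite{PS} and $2$ \cite{ZL}. Theorem \ref{thm:circuit} shows that any further lower bound there must use a method that fails for circuits with a small probability of error.

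\appendix
\section{Proof of Lemma \ref{lem:smallball}}\label{app}
We use the Littlewood--Offord inequality of Erd\H{o}s \cite{Erd} in the following form. Suppose that at least $k$ coefficients of a sum with independent uniform signs have absolute value at least $h>0$. Then the sum lies in any given half-open interval of length $2h$ with probability at most $2^{-k}\binom{k}{\lfloor k/2\rfloor}\le k^{-1/2}$.

\begin{proof}[Proof of Lemma \ref{lem:smallball}]
Let $m=1/p$. Assign each index independently and uniformly to one of the blocks $S_1,\ldots,S_m$, so that each block is distributed as $S$. Put $Y_u=\ba_{S_u}^\top\bx_{S_u}$ and $Z=b+Y_1+\cdots+Y_m$, and define the events
\begin{align*}
G_u=\big\{Y_u\ne0\ \text{ and }\ |Z|\le(2\Lambda+1)|Y_u|\big\}.
\end{align*}

Condition on the blocks and on $\bx_{S_u^c}$, and suppose that the gate is $\Lambda$-critical for $S_u$. Let $\sigma=\|\ba_{S_u}\|_2>0$. Since $\EE Y_u^2=\sigma^2$ and $\EE Y_u^4\le3\sigma^4$, the Paley--Zygmund inequality gives $|Y_u|\ge\sigma/2$ with probability at least $3/16$. In that case $|Z|\le\Lambda\sigma+|Y_u|\le(2\Lambda+1)|Y_u|$, so $G_u$ holds. Averaging over $u$ gives
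\begin{align}\label{pz}
\PP(\text{the gate is $\Lambda$-critical})\le\frac{16}{3m}\sum_{u=1}^m\PP(G_u).
\end{align}

Next condition on the blocks and on $|Y_1|,\ldots,|Y_m|$. The signs of the nonzero $Y_u$ are then independent and uniform. Order the nonzero values $|Y_u|$ decreasingly, and let $u$ have rank $k$. The event $G_u$ confines $Z$ to an interval covered by at most $2\Lambda+2\le4\Lambda$ half-open intervals of length $2|Y_u|$. By Erd\H{o}s's inequality, its conditional probability is at most $4\Lambda/\sqrt k$. Summing over the ranks gives $\sum_u\PP(G_u)\le8\Lambda\sqrt m$. The right-hand side of (\ref{pz}) is therefore at most $\frac{128}{3}\Lambda/\sqrt m\le43\Lambda\sqrt p$.
\end{proof}
\end{document}
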